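\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hphantom{.}\hfill $\Box$\medbreak}
\newcommand{\proof}{\noindent{\bf Proof \ }}
\newcommand{\ii}{\mathbf{i}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Construction}[Theorem]{Construction}

\begin{document}

\begin{center}
{\Large\bf Strongly explicit constructions for Steiner systems and perfect two-dimensional optical orthogonal codes with arbitrary $\lambda$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent {\bf Abstract:} For every weight $k$ and every correlation $1\leq\lambda\leq k-2$, we construct two-dimensional $(u\times v,k,\lambda)$ optical orthogonal codes that attain the Johnson bound and have deterministic encoders and decoders running in time $O(\log^3 uv)$. The construction applies whenever the divisibility conditions hold, $v$ is coprime to $k(k-1)\cdots(k-\lambda)$, and $u$ exceeds a constant independent of $v$. The case $v=1$ is a strongly explicit form of the existence theorem for designs: for all $k>t\geq2$ and all large admissible $n$, there is a Steiner system $S(t,k,n)$ in which the block through any $t$ points can be computed in time $O(\log^3 n)$.

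\section{Introduction}

Optical orthogonal codes supply the signatures of the users in an optical code-division multiple access network \cite{csw}. In a two-dimensional code, a signature is a pattern of pulses on $u$ wavelengths and $v$ time slots \cite{yk}.

Let $I_u=\{0,1,\ldots,u-1\}$. A {\em codeword} of weight $k$ is a $k$-subset $C$ of $I_u\times Z_v$, and its {\em shift} by $\delta\in Z_v$ is $C+\delta=\{(i,x+\delta):(i,x)\in C\}$. A {\em $2$-D $(u\times v,k,\lambda)$-OOC} is a family of codewords such that $|C\cap(C'+\delta)|\leq\lambda$ unless $C=C'$ and $\delta=0$. Throughout the paper we put
$$t=\lambda+1,\qquad n=uv,\qquad N=k(k-1)\cdots(k-t+1),\qquad N_i={k-i\choose t-i},$$
and assume $k>t\geq2$. No $t$-set lies in two shifted codewords, so the number of codewords is at most
$$M=\frac1v{n\choose t}\Big/{k\choose t}.$$
This is the Johnson bound without its integer parts. A code with $M$ codewords is called {\em perfect}, and a perfect code is optimal. Its shifted codewords form a {\em Steiner system} $S(t,k,n)$, that is, every $t$-set lies in exactly one of them. Hence $n$ must be {\em admissible}: $N_i$ divides ${n-i\choose t-i}$ for $0\leq i<t$.

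To use a code one has to produce the signature of a given user, and to recognize a user from the pulses received. Since $M$ is of order $n^t/v$, both tasks should be carried out without generating the whole code. We call a family of codes or designs {\em strongly explicit} if this can be done deterministically in time polynomial in $\log n$. Our main result is the following.

\begin{Theorem}\label{main}
For all $k>t\geq2$ there are a constant $u_0$ and two deterministic algorithms with the following property. Suppose that $u\geq u_0$, $\gcd(v,N)=1$ and $n=uv$ is admissible. Then there is a perfect $2$-D $(u\times v,k,t-1)$-OOC $\{C_1,\ldots,C_M\}$ such that
\begin{enumerate}
\item[{\rm (1)}] given $u$, $v$ and $j$, the first algorithm returns $C_j$;
\item[{\rm (2)}] given $u$, $v$ and any $t$-subset $T$ of $I_u\times Z_v$, the second algorithm returns the unique pair $(j,\delta)$ with $T\subseteq C_j+\delta$.
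\end{enumerate}
Both algorithms run in time $O(\log^3n)$.
\end{Theorem}

Taking $v=1$ gives the following.

\begin{Corollary}\label{steiner}
For all $k>t\geq2$ and all sufficiently large admissible $n$, there is an $S(t,k,n)$ in which the $j$-th block, and the block through any given $t$ points, are computed deterministically in time $O(\log^3n)$.
\end{Corollary}

All implied constants depend only on $k$ and $t$. The algorithms contain finite tables, which also depend only on $k$ and $t$. We prove that these tables exist, but they are far too large to be written down, and $u_0$ is very large.

\subsection{Literature review}

Cao and Wei \cite{cw} described $2$-D OOCs as packings with a group action. Feng and Chang \cite{fc} developed filling and weighting constructions for $\lambda=2$, and obtained infinite families of optimal codes of weight four. Alderson and Mellinger \cite{am} derived optimal codes with $\lambda\leq2$ from Singer groups. Recently Liu and Feng \cite{lf} settled the existence of symmetric cyclic Steiner quadruple systems, which gives further perfect codes of weight four. For general $k$ and $\lambda$, Chee \cite{chee} proved a group-invariant Erd\H{o}s--Hanani theorem, which yields codes of asymptotically optimal size.

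For $v=1$, the existence of $S(t,k,n)$ for all large admissible $n$ is due to Wilson \cite{w75} when $t=2$ and to Keevash \cite{k1} in general. Other proofs appear in \cite{dp,gklo,k4}. These general proofs run a random process on all $n$ points, and they do not provide a way to find one block without the others. We know of no published strongly explicit infinite family of Steiner systems with $t\geq4$. Table I compares these results with ours.

{\footnotesize
\begin{center}
{\bf Table I\\ Perfect and nearly perfect $2$-D $(u\times v,k,\lambda)$-OOCs}\vspace{6pt}

\begin{tabular}{|c|c|c|c|c|}\hline
$(k,\lambda)$ & Orders & Code size & Method & Reference\\\hline
$(q+1,2)$ & certain $u,v$ with $uv=q^s+1$ & $M$ & finite geometry & \cite{am}\\\hline
$(4,2)$ & certain infinite families & $M$ & recursion, matchings & \cite{fc,lf}\\\hline
any & $v=1$, $u$ large and admissible & $M$ & randomized & \cite{k1}\\\hline
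any, $\lambda\geq2$ & $uv$ large & $(1-o(1))M$ & randomized & \cite{chee}\\\hline
any & $u\geq u_0$, $\gcd(v,N)=1$, $uv$ admissible & $M$ & strongly explicit & Theorem \ref{main}\\\hline
\end{tabular}
\end{center}}

Our construction turns a design of bounded index into one of index one by giving each point a large weight. This idea goes back to Wilson \cite{w75} and Blanchard \cite{bl}. We use a decomposition theorem of Keevash \cite{k2,k3}, but only for hypergraphs of bounded size. The octahedra of Section 3 are those of Graver and Jurkat \cite{gj}, and the sparse reserves of Section 5 play a role similar to that of the integral absorbers in \cite{k4}.

\subsection{Outline of the paper}

We split the $t$-subsets of $I_u\times Z_v$ into hypergraphs of bounded size, each of which can be computed quickly and can be decomposed into blocks. Section 2 introduces the places where these hypergraphs live, called sheets. The main difficulty is that every one of them must satisfy its own divisibility conditions. Section 3 gives a signed design modulo $N$ that is computed by a finite automaton, and this tells each sheet which residues its degrees should have. Section 4 gives a filling construction for a single sheet. Section 5 gives a weighting construction that distributes the $t$-sets among the sheets with the prescribed residues. Theorem \ref{main} is proved in Section 6, and Section 7 contains some open problems. Two longer proofs are given in the Appendices.

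\section{Combinatorial descriptions}

\subsection{Chains}

An {\em $i$-chain} on a set $X$ is a function $F$ on the $i$-subsets of $X$, with values in the integers or in the integers modulo a fixed number. A {\em $t$-graph}, that is, a family of $t$-sets, is regarded as a $t$-chain with values $0$ and $1$. The {\em degree} of a set $S$ in $F$ is
$$d_F(S)=\sum_{T\supseteq S}F(T).$$
The {\em boundary} of a $k$-chain $\Psi$ is the $t$-chain $\partial\Psi(T)=d_\Psi(T)$. Thus a Steiner system is a family of $k$-sets whose boundary is the constant chain $\mathbf 1$. The degree of an $i$-set in an integral boundary is always divisible by $N_i$, and the converse also holds.

\begin{Theorem}\label{integral}{\rm (\cite{gj,w73})}
Let $|X|\geq k+t$. An integral $t$-chain $F$ on $X$ is the boundary of an integral $k$-chain if and only if $N_i$ divides $d_F(S)$ for every $i$-set $S$, $0\leq i\leq t$.
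\end{Theorem}

Each $N_i$ divides $N$. Hence $N$ times a single $t$-set is a boundary within any $(k+t)$-set containing it.

\subsection{Fibres and sheets}

Let $w_0$ be a large constant, to be chosen after all the other constants, and put $u_0=w_0$. For $u\geq u_0$ let
$$m=\lfloor u/w_0\rfloor,\qquad w=\lfloor u/m\rfloor,\qquad r=u-mw.$$
Then $w_0\leq w<2w_0$ and $0\leq r<m$. Split $I_u$ into $m$ consecutive intervals, the first $r$ of length $w+1$ and the others of length $w$. In this way $I_u\times Z_v$ is identified with the set $X$ of triples $(y,x,a)$, where $(y,x)$ lies in
$$A=Z_m\times Z_v,$$
and $0\leq a\leq w$ if $y<r$, while $0\leq a<w$ otherwise. We call $(y,x)$ the {\em position} of the point and $a$ its {\em label}. The points with a given position form a {\em fibre}. Shifts change $x$ and preserve labels.

Let $h=k+t$. For $f=(f_0,\ldots,f_{t-1})\in A^t$ put
$$f(j)=\sum_{s=0}^{t-1}{j-1\choose s}f_s,\qquad 1\leq j\leq h.$$
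The values $f(1),\ldots,f(t)$ can be prescribed arbitrarily, since the corresponding matrix is unitriangular. For any $t$ distinct indices $j$ the corresponding integer matrix has nonzero determinant. Fix a common multiple $D>2t$ of all these determinants, and let $E=\{-D,\ldots,D-1\}^2$.

A {\em sheet} is a pair $\sigma=(f,\epsilon)\in A^t\times E^h$. It has $h$ {\em slots}, and slot $j$ has position $\sigma(j)=f(j)+\epsilon_j\in A$. The shift $\sigma+\delta$ is obtained by adding $(0,\delta)$ to $f_0$, so $Z_v$ acts freely on the sheets. A sheet is {\em normalized} if the second coordinate of $f_0$ is zero.

Different slots may have the same position. Let $V_1,\ldots,V_p$ be the distinct fibres at the positions of $\sigma$, and let $\mu_j$ be the number of slots at the position of $V_j$. The {\em index} of a set $S\subseteq V_1\cup\cdots\cup V_p$ is the vector $(|S\cap V_1|,\ldots,|S\cap V_p|)$. We say that $S$, or its index, {\em fits} $\sigma$ if $|S\cap V_j|\leq\mu_j$ for every $j$.

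\begin{Example}
When $t=2$ and $k=3$, the positions of a sheet form a five-term arithmetic progression in $A$, each term being moved by a bounded amount. A triple fits the sheet if its points can be placed in three different slots with the right positions.
\end{Example}

A {\em representation} of $(e_1,\ldots,e_t)\in A^t$ consists of a sheet $\sigma$ and distinct slots $j_1,\ldots,j_t$ with $\sigma(j_s)=e_s$ for all $s$. We write $(a)_b=a(a-1)\cdots(a-b+1)$.

\begin{Lemma}\label{reps}
Every element of $A^t$ has exactly $\Lambda=(h)_t|E|^h$ representations.
\end{Lemma}

\proof Fix $j_1,\ldots,j_t$, and let $\varphi$ be the endomorphism $f\mapsto(f(j_1),\ldots,f(j_t))$ of $A^t$. Its image contains $DA^t$, and $E^t$ is equidistributed modulo $DA^t$. So for $|E|^t/|{\rm coker}\,\varphi|$ choices of $(\epsilon_{j_1},\ldots,\epsilon_{j_t})$ the equations $f(j_s)=e_s-\epsilon_{j_s}$ are solvable. Each such choice gives $|\ker\varphi|=|{\rm coker}\,\varphi|$ solutions. The other $h-t$ offsets are arbitrary. \qed

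\subsection{Automatic functions}

There are finitely many values of $w$, so we may treat $w$ as fixed. Points, sheets and subsets of $X$ of bounded size are tuples of residues modulo $m$ or $v$ and of elements of fixed finite sets. All variables below are of this kind.

A relation among such variables is {\em automatic} if it is recognized by one finite automaton that reads, in parallel, the binary expansions of the variables and of $m,r,v$. A function is automatic if its graph is. Order, addition, and linear congruences modulo $m$ or $v$ with constant coefficients are automatic. Automatic relations are closed under Boolean operations and quantifiers \cite{bhmv}. In particular, choosing the lexicographically least solution of an automatic condition is an automatic function. We also need the following standard facts.

\begin{Lemma}\label{auto}
\begin{enumerate}
\item[{\rm (1)}] The value of an automatic function is computed in time $O(\log n)$.
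\item[{\rm (2)}] If $F(a,b)$ is automatic with values in $Z_q$, where $q$ is fixed, then $\sum_bF(a,b)$ is automatic.
\item[{\rm (3)}] If $F(a,b)$ is automatic with bounded nonnegative integer values, then the integer $\sum_bF(a,b)$ is computed in time $O(\log^2n)$.
\end{enumerate}
\end{Lemma}

\proof Part (1) is a search for an accepting path in a layered graph of bounded width and length $O(\log n)$. For (2) and (3), take a deterministic automaton whose final state determines $F(a,b)$. While reading $a$, record for each state the number of prefixes of $b$ that lead to it. Modulo $q$ this takes finite memory. Over the integers it takes $O(\log n)$ additions of numbers with $O(\log n)$ digits. \qed

\section{A construction for signed designs}

Order $X$ lexicographically. The positions of two consecutive points differ by $(0,0)$, $(0,1)$ or $(1,1)$ in $A$.

An $i$-chain is {\em null} if every set of size less than $i$ has degree zero. Given $2i$ distinct points $x_1,x_1',\ldots,x_i,x_i'$, the {\em octahedron}
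$$O=(x_1-x_1')\cdots(x_i-x_i')$$
is the $i$-chain obtained by expanding the product and reading each monomial as a set, called a {\em corner}. It is null, since a set of size less than $i$ misses one of the pairs. We call $O$ {\em local} if $x_j$ and $x_j'$ are less than $2i$ places apart in $X$ for each $j$. For $i=0$ the only octahedron is the empty set with coefficient $1$.

\begin{Lemma}\label{null}
Let $0\leq i\leq t$, let $q$ be fixed, and let $B$ be an automatic null $i$-chain on $X$ with values in $Z_q$. Then $B=\sum_Oc(O)O$, where $O$ runs over the local octahedra and $c$ is automatic.
\end{Lemma}

The proof is given in Appendix I.

\begin{Construction}\label{signed}
Suppose that $n$ is admissible and $\gcd(v,N)=1$. Then there are $k$-chains $\Psi_\sigma$ modulo $N$, one for each sheet $\sigma$, such that
\begin{enumerate}
\item[$(1)$] $\Psi_\sigma$ is supported on $k$-sets that fit $\sigma$;
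\item[$(2)$] $\sum_\sigma\partial\Psi_\sigma\equiv\mathbf 1\pmod N$;
\item[$(3)$] $\Psi_{\sigma+\delta}(Q+\delta)=\Psi_\sigma(Q)$ for all $\delta\in Z_v$;
\item[$(4)$] the function $(\sigma,Q)\mapsto\Psi_\sigma(Q)$ is automatic.
\end{enumerate}
\end{Construction}

\proof {\bf Step 1 (extending octahedra).} Let $O=\prod_{j\leq i}(x_j-x_j')$ be local. Let $f\in A^t$ be such that $f(j)$ is the position of $x_j$ for $j\leq i$, and $f(j)=0$ for $i<j\leq t$. Choose $k-i$ further points, distinct from each other and from the points of $O$, at the positions $f(i+1),\ldots,f(k)$. We take the least available labels, which is possible since $w\geq k+t$. Adding these points to every corner of $O$ gives a $k$-chain $\widehat O$.

The positions of $x_j$ and $x_j'$ differ by an element of $E$, so every $k$-set in $\widehat O$ fits some sheet. A set that misses one of the pairs $\{x_j,x_j'\}$ has degree zero in $\partial\widehat O$. Consequently
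\begin{equation}\label{octa}
d_{\partial\widehat O}(S)=0\ \mbox{ if }|S|<i,\qquad d_{\partial\widehat O}(S)=N_iO(S)\ \mbox{ if }|S|=i.
\end{equation}

{\bf Step 2 (correcting the degrees).} We construct automatic $k$-chains $\Theta_0,\ldots,\Theta_t$ with bounded integer values, supported on sets that fit some sheet. Put
$$F_i=\mathbf 1-\partial(\Theta_0+\cdots+\Theta_{i-1}).$$
We require that all sets of size less than $i$ have degree divisible by $N^{t+2-i}$ in $F_i$. There is nothing to require for $i=0$.

Suppose that this holds for some $i\leq t$, and let $q=N^{t+1-i}$. Since $n$ is admissible, $B(S)=d_{F_i}(S)/N_i$ is an integer for every $i$-set $S$. By Lemma \ref{auto}(2), $B$ is automatic modulo $q$. For a set $S$ of size $s<i$ we have
$$N_id_B(S)={t-s\choose i-s}d_{F_i}(S)\equiv0\pmod{Nq}.$$
As $N_i$ divides $N$, the chain $B$ is null modulo $q$. Write $B\equiv\sum c(O)O$ by Lemma \ref{null}, and let $\Theta_i$ be $\sum c(O)\widehat O$ with its values reduced modulo $q$. It is automatic by Lemma \ref{auto}(2). By (\ref{octa}), all sets of size at most $i$ have degree divisible by $q$ in $F_{i+1}$, as required.

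In the end $F_{t+1}\equiv0\pmod N$. So $\Theta=\Theta_0+\cdots+\Theta_t$ satisfies $\partial\Theta\equiv\mathbf 1\pmod N$.

{\bf Step 3 (averaging).} Let $\Psi'_\sigma(Q)=\Theta(Q)$ if $\sigma$ is the least sheet that $Q$ fits, and $\Psi'_\sigma(Q)=0$ otherwise. These chains satisfy (1), (2) and (4). Put
$$\Psi_\sigma(Q)=v^{-1}\sum_{\delta\in Z_v}\Psi'_{\sigma+\delta}(Q+\delta)\pmod N.$$
This gives (3) and preserves (1) and (2). It preserves (4) by Lemma \ref{auto}(2), since $v^{-1}$ depends only on $v$ modulo $N$. \qed

\section{Auxiliary designs and a filling construction}

\subsection{Partite decompositions}

Let $H$ be a $t$-graph with vertex parts $P_1,\ldots,P_p$, and let $G$ be a $t$-graph with vertex parts $V_1,\ldots,V_p$. Indices of sets are taken with respect to these parts. Write $G_\ii$ for the family of edges of index $\ii$, and
$$\rho_\ii(G)=|G_\ii|\Big/\prod_j{|V_j|\choose i_j}$$
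for its density. The {\em degree vector} of a set $S$ in $G$ is $(d_{G_\ii}(S))_\ii$, and similarly for $H$.

We call $G$ {\em $H$-divisible} if, for every set $S$, its degree vector in $G$ is an integral combination of the degree vectors in $H$ of sets having the same index as $S$. Let $G(S)$ be the set of points that extend a $(t-1)$-set $S$ to an edge, and let $\ii(S,j)$ be the index of $S$ with its $j$-th entry increased by one. We call $G$ {\em $(c,\ell)$-typical} if
$$|V_j\cap G(S_1)\cap\cdots\cap G(S_s)|=(1\pm c)|V_j|\prod_{l=1}^s\rho_{\ii(S_l,j)}(G)$$
for every $j$ and all distinct $(t-1)$-sets $S_1,\ldots,S_s$ with $s\leq\ell$. We use Keevash's generalized partite decomposition theorem in the case of constant densities; see \cite{k3} for the formulation in terms of typicality.

\begin{Theorem}\label{keevash}{\rm (\cite{k2,k3})}
For every partitioned $t$-graph $H$ and every $\rho>0$ there are $c>0$, $\ell$ and $w_1$ such that the following holds for $w\geq w_1$. Let $G$ be $H$-divisible and $(c,\ell)$-typical, with $w\leq|V_j|\leq2w$ for all $j$. Suppose that $\rho_\ii(G)\geq\rho$ whenever $H_\ii\neq\emptyset$, and that $G_\ii=\emptyset$ otherwise. Then $G$ can be partitioned into copies of $H$, each of which maps every $P_j$ into $V_j$.
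\end{Theorem}

\subsection{Filling a sheet}

Fix a sheet $\sigma$ with fibres $V_1,\ldots,V_p$ and multiplicities $\mu_1,\ldots,\mu_p$. For an index $\ii$ with sum $t$, put
$$b_\ii=\prod_j{\mu_j\choose i_j},\qquad \rho_\ii=\frac1\Lambda\prod_j(\mu_j)_{i_j}.$$
Both numbers are zero if $\ii$ does not fit $\sigma$, and otherwise $\rho_\ii\geq1/\Lambda$.

Let $H$ be the vertex-disjoint union of ${h\choose k}$ complete $t$-graphs, one on a copy of each $k$-set of slots. Put a vertex in $P_j$ if its slot is at the position of $V_j$. Then
\begin{equation}\label{H}
|H_\ii|={h-t\choose k-t}b_\ii.
\end{equation}
There are finitely many possibilities for $H$. Fix $\ell\geq{k\choose t-1}$ large enough for Theorem \ref{keevash} with all of them and with $\rho=1/(2\Lambda)$.

\begin{Construction}\label{filling}{\rm (Filling Construction)}
Let $w$ be sufficiently large, and let $G$ be a family of $t$-sets that fit $\sigma$. Suppose that
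\begin{enumerate}
\item[{\rm (G1)}] for every $j$ and all distinct $(t-1)$-subsets $S_1,\ldots,S_s$ of $V_1\cup\cdots\cup V_p$, $s\leq\ell$,
$$|V_j\cap G(S_1)\cap\cdots\cap G(S_s)|=w\prod_l\rho_{\ii(S_l,j)}\pm w^{2/3};$$
\item[{\rm (G2)}] $|G_\ii|=b_\ii w^t/\Lambda\pm w^{t-1}\log^2w$ for every $\ii$;
\item[{\rm (G3)}] there is a $k$-chain $\Psi$, supported on sets that fit $\sigma$, such that every set of size less than $t$ has the same degree vector modulo $N$ in $G$ as in $\partial\Psi$.
\end{enumerate}
Then there is a family of $k$-sets whose boundary is $G$.
\end{Construction}

\proof By a clique we mean the complete $t$-graph on a $k$-set that fits $\sigma$. Asymptotic notation in this proof refers to $w\to\infty$.

{\bf Step 1 (degree vectors).} For $|S|<t$, let $L_S$ be the group generated by the degree vectors of $S$ in cliques. Suppose that $T\supseteq S$ is a $t$-set of index $\ii$ that fits $\sigma$. Extend $T$ to a set of index $(\mu_1,\ldots,\mu_p)$. This set has $k+t$ points and all its subsets fit $\sigma$. By Theorem \ref{integral}, $L_S$ contains $N$ times the unit vector at $\ii$. It now follows from (G3) that the degree vector of $S$ in $G$ lies in $L_S$. This remains true when edge-disjoint cliques are removed from $G$.

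Every clique has the same index as some component of $H$. Hence the condition for $H$-divisibility holds when $0<|S|<t$, and it is trivial when $|S|\geq t$.

{\bf Step 2 (edge counts).} For $S=\emptyset$ we need the vector $g=(|G_\ii|)$ to be a multiple of $g_H=(|H_\ii|)$. Both vectors lie in $L_\emptyset$. By (G2) and (\ref{H}), there is an integer $q$ such that $g-qg_H$ has norm $O(R)$, where $R=w^{t-1}\log^2w$. The group $L_\emptyset$ is generated by the edge-count vectors of the components of $H$, and these do not depend on $w$. So $g-qg_H$ is an integral combination of them with coefficients $O(R)$. Their sum is $g_H$, so after decreasing $q$ by $O(R)$ the coefficients are nonnegative.

It therefore suffices to remove from $G$ a prescribed number $O(R)$ of edge-disjoint cliques of each index. We remove them one at a time, avoiding every $(t-1)$-set that already lies in $\sqrt w$ removed cliques. By (G1), choosing the points one after another, $G$ contains $\Omega(w^k)$ cliques of each index that fits $\sigma$. Of these, $O(Rw^{k-t})$ contain a removed edge, and $O(Rw^{-1/2}w^{k-t+1})$ contain an avoided set. Both numbers are $o(w^k)$, so the removal can be completed.

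{\bf Step 3 (decomposition).} The remaining $t$-graph is $H$-divisible. Each $(t-1)$-set has lost $O(\sqrt w)$ edges. By (G1) and (G2), the remaining $t$-graph is $(o(1),\ell)$-typical with densities $(1+o(1))\rho_\ii$. Theorem \ref{keevash} partitions it into copies of $H$, and each copy is a union of cliques. \qed

\section{A weighting construction}

We now distribute the $t$-subsets of $X$ among the sheets. For a multiset of $t$ positions, the $t$-subsets of $X$ having exactly these positions form a {\em cell}. The cells partition the $t$-subsets of $X$. The order of a shift that fixes a cell divides $t$. Since $t$ divides $N$ and $\gcd(v,N)=1$, the group $Z_v$ acts freely on the cells.

In each orbit of cells, choose the lexicographically least list $e=(e_1,\ldots,e_t)$ of the positions of a member, and call the corresponding cell {\em reduced}. The {\em shape} of a reduced cell records which entries of $e$ are equal and the sizes of their fibres. Reduced cells of the same shape are identified with each other by means of the labels. For each $w$, the number of shapes is bounded in terms of $t$.

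\subsection{Colouring the cells}

Two distinct reduced cells are {\em adjacent} if they have shifts that fit a common sheet. By Lemma \ref{reps}, this graph has maximum degree at most $\Delta=\Lambda{h\choose t}$. The neighbours of a cell are given by automatic functions.

\begin{Lemma}\label{colour}
The reduced cells have a proper colouring with $\chi$ colours, where $\chi$ depends only on $k$ and $t$, in which the colour of any cell is computed in time $O(\log^2n)$.
\end{Lemma}

\proof We use the method of Cole and Vishkin \cite{cv}, in the form given in \cite{gps}. Start with the binary encodings of the lists $e$ as colours, all padded to the same length $O(\log n)$. In one round, a cell writes down for each neighbour the first place at which their colours differ, together with its own bit at that place. It pads this list to $\Delta$ entries with copies of the pair consisting of the first place and its own first bit. The list is its new colour.

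The new colouring is proper, since the entry that a cell writes for a neighbour cannot occur in the list of that neighbour. A round changes the length $L$ of the colours to $\Delta(\lceil\log_2L\rceil+1)$. After $O(\log^*n)$ rounds the length is bounded in terms of $\Delta$. The final colour of a cell is determined by $\Delta^{O(\log^*n)}=O(\log n)$ cells, and each of them is processed in time $O(\log n)$. \qed

\subsection{Reserves}

For two $t$-chains on a cell, write $F\sim F'$ if every set of size less than $t$ has the same degree modulo $N$ in both. We use the following theorem on additive bases.

\begin{Theorem}\label{lmp}{\rm (\cite{lmp})}
Let $\mathcal Q$ be a nontrivial finite abelian group of exponent $N$. Let $B_1,\ldots,B_s$ be generating subsets of $\mathcal Q$, where $s>2N\ln\log_2|\mathcal Q|$. Then every element of $\mathcal Q$ can be written as $\sum_{j=1}^s\sum_{b\in A_j}b$ with $A_j\subseteq B_j$.
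\end{Theorem}

\begin{Lemma}\label{reserve}
Let $w$ be sufficiently large. Every cell has disjoint subfamilies $R_1$ and $R_2$, with each $(t-1)$-set in $O(\log w)$ of their members, that have the following property. For $R\in\{R_1,R_2\}$ and any $t$-chains $z_1,\ldots,z_{\Lambda-1}$ on the cell, there is a partition $R=U_1\cup\cdots\cup U_\Lambda$ with $U_j\sim z_j$ for all $j<\Lambda$.
\end{Lemma}

\proof Let $\mathcal Q$ be the group of $t$-chains on the cell modulo $\sim$. It has exponent $N$. There are $O(w^{t-1})$ relevant sets of size less than $t$, so $\log|\mathcal Q|=O(w^{t-1})$.

Fix $s\in Z_w$. For a member $T$ of the cell, let $\theta(T)\in\{0,\ldots,w-1\}$ be the sum of its labels minus $s$, reduced modulo $w$. We claim that
$$B_s=\{T:\theta(T)<2t^2\}$$
generates $\mathcal Q$. Let $T=\{x_1,\ldots,x_t\}$ have $\theta(T)\geq2t^2$. Choose distinct points $x_1',\ldots,x_t'$ outside $T$, with $x_j'$ in the fibre of $x_j$, such that the label of $x_j'$ is smaller than that of $x_j$ by one of $1,\ldots,2t$ modulo $w$. Then $\prod(x_j-x_j')\sim0$, and all corners other than $T$ have a smaller value of $\theta$. The claim follows by induction on $\theta(T)$.

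Each $(t-1)$-set lies in at most $4t^2$ members of $B_s$. The families $B_s$ with $s=0,2t^2,4t^2,\ldots$ are disjoint as long as $s+2t^2\leq w$. By Theorem \ref{lmp}, a union of $O(\log w)$ of them contains a subfamily representing any given element of $\mathcal Q$. Let each of $R_1$ and $R_2$ consist of $\Lambda-1$ such unions, all disjoint. Take $U_j$ from the $j$-th union, and let $U_\Lambda$ be the rest. \qed

\subsection{Distributing the $t$-sets}

\begin{Construction}\label{weighting}{\rm (Weighting Construction)}
Let $w_0$ be sufficiently large. Suppose that $n$ is admissible and $\gcd(v,N)=1$. Then the $t$-subsets of $X$ can be partitioned into families $G_\sigma$, one for each sheet, such that
\begin{enumerate}
\item[$(1)$] the members of $G_\sigma$ fit $\sigma$, and $G_\sigma$ satisfies {\rm (G1)}, {\rm (G2)} and {\rm (G3)};
\item[$(2)$] $G_{\sigma+\delta}=G_\sigma+\delta$ for all $\delta\in Z_v$;
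\item[$(3)$] given a $t$-set $T$, the sheet $\sigma$ with $T\in G_\sigma$ is computed in time $O(\log^2n)$;
\item[$(4)$] the function $\sigma\mapsto|G_\sigma|$ is automatic.
\end{enumerate}
\end{Construction}

\proof Steps 1 and 2 are carried out once for each $w$ and each shape. They do not depend on $m$, $r$ or $v$.

{\bf Step 1 (tables).} Fix $R_1$ and $R_2$ as in Lemma \ref{reserve}. Choose independently $\Gamma=\chi(2w)^{t\Lambda}$ uniformly random maps from the cell to $\{1,\ldots,\Lambda\}$. We call them {\em tables}, and regard each as a partition of the cell into $\Lambda$ classes.

{\bf Step 2 (first correction).} In each table, discard the values on $R_1\cup R_2$. By Lemma \ref{reserve}, we can distribute $R_1$ among the classes so that each of the first $\Lambda-1$ classes is $\sim0$. The vector of class sizes takes at most $(2w)^{t\Lambda}$ values, so $\chi$ of the corrected tables have the same vector. Keep these, and assign them to the $\chi$ colours.

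{\bf Step 3 (second correction).} Let $K$ be a reduced cell with list $e$. Write the $\Lambda$ representations of $e$ in lexicographic order, and let $\sigma_1,\ldots,\sigma_\Lambda$ be their sheets. These are exactly the sheets that the members of $K$ fit, possibly with repetitions.

Take the chains $\Psi_\sigma$ from Construction \ref{signed}. Let $z_j$ be the restriction of $\partial\Psi_{\sigma_j}$ to $K$ if $j$ is the first occurrence of the sheet $\sigma_j$, and let $z_j=0$ otherwise. Then
\begin{equation}\label{sumz}
z_1+\cdots+z_\Lambda\equiv\mathbf 1\pmod N\quad\mbox{on }K.
\end{equation}
Start from the corrected table belonging to the shape and the colour of $K$. Add to its classes the least partition of $R_2$ that Lemma \ref{reserve} provides for $z_1,\ldots,z_{\Lambda-1}$. This gives a partition $K=K_1\cup\cdots\cup K_\Lambda$ with $K_j\sim z_j$ for $j<\Lambda$. By (\ref{sumz}), also $K_\Lambda\sim z_\Lambda$.

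{\bf Step 4 (distribution).} For every reduced cell $K$, every $j$ and every $\delta\in Z_v$, put the members of $K_j+\delta$ into $G_{\sigma_j+\delta}$.

\medskip
Since $Z_v$ acts freely on the cells, Step 4 defines a partition, and (2) holds. The $t$-sets of a given index in a sheet $\sigma$ form one cell. By Step 3 and Construction \ref{signed}(3), the restrictions of $G_\sigma$ and $\partial\Psi_\sigma$ to this cell are related by $\sim$. This is (G3). In Appendix II we show that the tables in Step 1 can be chosen so that (G1) and (G2) hold for all $m,r,v$ and all sheets. We fix such a choice.

To find the sheet of $T$, we compute its reduced cell, the representations of $e$, the chains $z_j$ and the colour. The first three amount to a bounded number of values of automatic functions, and the colour is given by Lemma \ref{colour}. What remains is a look-up in a finite table. This proves (3).

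By Step 2, the numbers $|K_j|$ do not depend on the colour of $K$. They are determined by the shape and by $z_1,\ldots,z_\Lambda$, so they are automatic functions of $K$. Each $|G_\sigma|$ is a sum of a bounded number of them, selected by an automatic condition. This proves (4). \qed

\section{Strongly explicit perfect $2$-D $(u\times v,k,\lambda)$-OOCs}

\noindent{\bf Proof of Theorem \ref{main} \ } Choose $w_0$ large enough for Constructions \ref{signed}, \ref{filling} and \ref{weighting}, and take the partition given by Construction \ref{weighting}. For each normalized sheet $\sigma$, Construction \ref{filling} gives a family of $k$-sets with boundary $G_\sigma$. Let $\mathcal B_\sigma$ be the lexicographically least such family. Our code is the union of the families $\mathcal B_\sigma$.

Every sheet is a shift of a normalized sheet in exactly one way, and $\mathcal B_\sigma+\delta$ has boundary $G_{\sigma+\delta}$. Hence every $t$-set lies in $C+\delta$ for exactly one pair consisting of a codeword $C$ and a shift $\delta$. So the code is a perfect $2$-D $(u\times v,k,t-1)$-OOC.

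Order the codewords first by their sheets and then lexicographically. A sheet has a bounded number of points. Thus $G_\sigma$ is computed in time $O(\log^2n)$ by Construction \ref{weighting}(3), and $\mathcal B_\sigma$ is then found by a search of bounded size. The number of codewords that precede those of $\mathcal B_\sigma$ is
$$\nu(\sigma)={k\choose t}^{-1}\sum_{\tau<\sigma}|G_\tau|,$$
where $\tau$ runs over the normalized sheets. By Construction \ref{weighting}(4) and Lemma \ref{auto}(3), it is computed in time $O(\log^2n)$.

Given $j$, the first algorithm finds by binary search the last normalized sheet $\sigma$ with $\nu(\sigma)<j$. This takes $O(\log n)$ evaluations of $\nu$. It returns member number $j-\nu(\sigma)$ of $\mathcal B_\sigma$.

Given $T$, the second algorithm finds the normalized sheet $\sigma$ and the shift $\delta$ with $T\in G_{\sigma+\delta}$. It then finds the member of $\mathcal B_\sigma$ that contains $T-\delta$, and adds its rank in $\mathcal B_\sigma$ to $\nu(\sigma)$ to obtain $j$.

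Computing $m,w,r$ and passing between $I_u\times Z_v$ and $X$ take time $O(\log^2n)$. So both algorithms run in time $O(\log^3n)$. \qed

\section{Conclusion}

We have constructed perfect $2$-D OOCs of every weight and correlation, and Steiner systems of every strength, that can be encoded and decoded in polylogarithmic time. For $u\geq u_0$ and $\gcd(v,N)=1$, such a code is obtained for every pair $(u,v)$ for which a perfect code can exist.

Three questions remain open here. First, the method needs a large constant number of wavelengths, because the fibres are made of wavelengths. It would be interesting to have strongly explicit perfect codes with $u=1$.

Second, the condition $\gcd(v,N)=1$ is used only for the averaging in Construction \ref{signed} and for the free action on the cells. It cannot simply be dropped. Feng and Chang \cite{fc} showed that no perfect $2$-D $(u\times v,4,2)$-OOC exists when $u\equiv4,8\pmod{12}$ and $v\equiv2,4\pmod6$, although $uv$ is then admissible. It would be interesting to extend Theorem \ref{main} to all $v$ for which a perfect code exists.

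Third, our tables come from Theorem \ref{keevash} and a probabilistic argument. Replacing them by formulas of moderate size would be needed before the construction could be used in practice.

\begin{center}{\bf Appendix I}\end{center}

\noindent{\bf Proof of Lemma \ref{null}:} The case $i=0$ is trivial. For $i\geq1$, number the points of $X$ as $1,\ldots,n$ in their order. We only use comparison, the successor function and the first $2i$ points, all of which are automatic. Call a set $\{x_1<\cdots<x_i\}$ {\em standard} if $x_j\geq2j$ for every $j$. These sets index the standard basis of a Specht module \cite{james}, and the first two steps are a version of the usual straightening argument.

{\bf Step 1.} We show that a null $i$-chain $B$ that vanishes on all standard sets is zero. Otherwise let $\{x_1<\cdots<x_i\}$ be the last set in the support of $B$ in colexicographic order, and choose $j$ with $x_j<2j$. For $j$-sets $U$ disjoint from $\{x_{j+1},\ldots,x_i\}$, put
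$$B'(U)=B(U\cup\{x_{j+1},\ldots,x_i\}).$$
Then $B'$ is null, and by the choice of the set it is supported on subsets of $\{1,\ldots,x_j\}$. The set $W=\{1,\ldots,x_j\}\setminus\{x_1,\ldots,x_j\}$ has fewer than $j$ points. By inclusion and exclusion,
$$B'(\{x_1,\ldots,x_j\})=\sum_{S\subseteq W}(-1)^{|S|}d_{B'}(S)=0,$$
which is a contradiction.

{\bf Step 2.} For a standard set $S=\{x_1<\cdots<x_i\}$, let $x_1'<\cdots<x_i'$ be the first $i$ points outside $S$. Then $x_j'<x_j$ and $x_j'\leq2i$. Put $O_S=\prod(x_j-x_j')$. Define the {\em height} of an $i$-set to be the sum of $\min(x,2i+1)$ over its points $x$. All corners of $O_S$ other than $S$ have smaller height than $S$.

Go through the possible heights in decreasing order. At each height, subtract from the current chain, for all standard sets $S$ of that height simultaneously, its value at $S$ times $O_S$. The number of rounds is bounded, and each round preserves automaticity by Lemma \ref{auto}(2). The final chain is null and vanishes on the standard sets, so it is zero by Step 1. Thus $B$ is a combination of octahedra with automatic coefficients.

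{\bf Step 3.} We make the pairs local one after another. Consider the $j$-th pair of an octahedron, and delete the other $2i-2$ points of the octahedron from $X$. Then $x_j-x_j'$ is the sum of the differences of consecutive remaining points between $x_j'$ and $x_j$. Two such points are less than $2i$ places apart in $X$. This writes the octahedron as a sum of octahedra in which the $j$-th pair is local and the other pairs are unchanged.

The relation between an old octahedron and a new one occurring in its sum is automatic. So the new coefficients are automatic by Lemma \ref{auto}(2). After $i$ such rounds all the octahedra are local. \qed

\begin{center}{\bf Appendix II}\end{center}

\noindent{\bf Proof of (G1) and (G2) in Construction \ref{weighting}:} Fix $w$. Consider any $m,r,v$ with $\gcd(v,N)=1$, and any sheet $\sigma$. To each orbit of cells that has a member fitting $\sigma$, assign one of the $\Gamma$ random tables of its shape, with different tables for different orbits. Let $G^*$ be the family that Step 4 would give to $\sigma$ if these tables were used without any correction.

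Consider the cell of index $\ii$ in $\sigma$, and its shift by $\delta$ that is reduced. Exactly $\prod_j(\mu_j)_{i_j}=\Lambda\rho_\ii$ representations of its list have the sheet $\sigma+\delta$. So a $t$-set of index $\ii$ belongs to $G^*$ with probability $\rho_\ii$.

As a function of the tables, $G^*$ is determined by the following data: the multiplicities $\mu_j$, the sizes of the fibres, and, for each index, the table used, the order in which its fibres are listed, and the set of table values that lead to $\sigma$. Hence, over all $m,r,v,\sigma$ and all assignments of tables, there are only $w^{O(1)}$ different random families $G^*$.

Different members of one cell use different table entries. By Hoeffding's inequality, with probability $1-e^{-\Omega(\log^2w)}$ we have
\begin{equation}\label{count}
|G^*_\ii|=\rho_\ii\prod_j{|V_j|\choose i_j}\pm w^{t/2}\log w=\frac{b_\ii w^t}{\Lambda}+O(w^{t-1}\log w).
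\end{equation}
Here we used $t\geq2$.

Next fix a fibre $V_j$ and distinct $(t-1)$-sets $S_1,\ldots,S_s$ with $s\leq\ell$. We may assume that every index $\ii(S_l,j)$ fits $\sigma$, since otherwise (G1) is trivial. Let $V'$ be the set of points of $V_j$ whose labels occur in none of the $S_l$. Then $|V'|=w+O(1)$.

We claim that the sets $S_l\cup\{x\}$, with $1\leq l\leq s$ and $x\in V'$, use pairwise different table entries. Suppose that $S_l\cup\{x\}$ and $S_{l'}\cup\{x'\}$ use the same entry. Different orbits of cells have different tables, so one of these sets is a shift of the other. Shifts preserve labels, so this shift maps $x$ to $x'$. The two points lie in the same fibre, and therefore the shift is zero. Thus $x=x'$ and $l=l'$, proving the claim.

It follows that the events $x\in G^*(S_1)\cap\cdots\cap G^*(S_s)$, for $x\in V'$, are independent and have probability $\prod_l\rho_{\ii(S_l,j)}$. With probability $1-e^{-\Omega(\log^2w)}$,
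\begin{equation}\label{nbr}
|V_j\cap G^*(S_1)\cap\cdots\cap G^*(S_s)|=w\prod_l\rho_{\ii(S_l,j)}+O(\sqrt w\log w).
\end{equation}

There are $w^{O(1)}$ conditions (\ref{count}) and (\ref{nbr}) in all. So for large $w$ there is a choice of the tables for which all of them hold.

In Construction \ref{weighting}, different orbits of cells that fit a common sheet have different colours by Lemma \ref{colour}, and hence different tables. Therefore each $G_\sigma$ is obtained from one of the families $G^*$ by changes inside the reserves only. By Lemma \ref{reserve}, these changes alter the left side of (\ref{nbr}) by $O(\log w)$ and the left side of (\ref{count}) by $O(w^{t-1}\log w)$. This gives (G1) and (G2) when $w$ is large. \qed

\end{document}
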